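\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{extTheorem}{Theorem}
\newtheorem*{definition}{Definition}

\title[Kummer Rigidity for Groups with Dense Finite Orbits]{Kummer Rigidity for Automorphism Groups with Dense Finite Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a group of automorphisms of a complex projective manifold of any dimension. Suppose that $\Gamma$ acts strongly irreducibly on a space of divisor classes containing a big and nef class, and that it has a cohomologically hyperbolic element. We prove that if the finite orbits of $\Gamma$ are Zariski dense, then $\Gamma$ comes from affine maps of an abelian variety. We also prove that two positive entropy automorphisms of a projective hyperk\"ahler manifold with a Zariski dense set of common periodic points either share an iterate or generate such a group.

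Arithmetic equidistribution forces the Green currents of $\Gamma$ to satisfy the linear relations that hold among their classes. These relations give an overdetermined elliptic system for the potentials. Its solutions are flat metrics, and a flat chart extends to a meromorphic uniformization of the manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the rigidity of groups $\Gamma$ of automorphisms of a connected complex projective manifold $X$, of arbitrary dimension $k$. A single automorphism with rich dynamics usually has a Zariski dense set of periodic points. For a large group, each further generator imposes new equations on a finite orbit, so a Zariski dense set of finite orbits should have a structural cause. We show that the cause is the set of torsion points of an abelian variety. Hyperk\"ahler manifolds, that is, simply connected compact K\"ahler manifolds whose $H^{2,0}$ is spanned by a symplectic form, are our main application.

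\subsection{Kummer Groups}

The following is the version for groups of the Kummer examples of \cite{CDup,Jang}; compare \cite{CD24}.

\begin{definition}[Kummer Group]
The pair $(X,\Gamma)$ is a \emph{Kummer group} if there are
\begin{itemize}
\item an abelian variety $\T$ and a finite group $G$ of affine automorphisms of $\T$, and
\item a birational morphism $X\to\T/G$,
\end{itemize}
such that every element of $\Gamma$ is induced by an affine automorphism of $\T$ normalizing $G$.
\end{definition}

\subsection{Statement of the Results}

Cantat--Dupont \cite{CDup} and Filip--Tosatti \cite{FT} characterized Kummer examples on surfaces by the regularity of the measure of maximal entropy. Jang \cite{Jang} treated projective hyperk\"ahler manifolds on which this measure is the volume. Using the surface theorem, Cantat and Dujardin \cite{CD24} proved that a group of surface automorphisms with Zariski dense finite orbits is Kummer, if it is defined over a number field and has both parabolic and loxodromic elements. Their proof depends on the genus one fibrations of the parabolic elements. The results on finite orbits in higher dimension \cite{AC,DTA} also concern groups of translations along abelian fibrations.

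Our main theorem needs no fibration, and holds in every dimension and over $\C$. Write $N^1(X)$ for the real N\'eron--Severi space and $d_j(f)$ for the dynamical degrees of $f$. An action is \emph{strongly irreducible} if every subgroup of finite index acts irreducibly. We use two hypotheses.
\begin{itemize}
\item[(H1)] $\Gamma$ acts strongly irreducibly on a subspace $\Pi\subset N^1(X)$ of dimension $\geq2$ which contains a big and nef class.
\item[(H2)] Some $f\in\Gamma$ is cohomologically hyperbolic: $d_j(f)\neq d_{j-1}(f)$ for $1\le j\le k$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $X$ be a complex projective manifold and let $\Gamma\subset\mathrm{Aut}(X)$ satisfy \textup{(H1)} and \textup{(H2)}. If the union of the finite orbits of $\Gamma$ is Zariski dense, then $(X,\Gamma)$ is a Kummer group.
\end{theorem}

On a hyperk\"ahler manifold we can assume much less. Say that $f_1,f_2$ \emph{share an iterate} if $f_1^m=f_2^n$ for some nonzero integers $m,n$. For an automorphism $f$ of positive entropy defined over $\overline\Q$, let $\hat h_f=\lim d_1(f)^{-n}(h\circ f^n+h\circ f^{-n})$ be its canonical height, where $h\geq0$ is an ample Weil height.

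\begin{theorem}\label{thm:hk}
Let $X$ be a projective hyperk\"ahler manifold, and let $f_1,f_2$ be automorphisms of positive entropy which do not share an iterate. Suppose that
\begin{enumerate}[(a)]
\item the common periodic points of $f_1$ and $f_2$ are Zariski dense, or
\item $X,f_1,f_2$ are defined over $\overline\Q$, and $\{\hat h_{f_1}+\hat h_{f_2}<\eps\}$ is Zariski dense for every $\eps>0$.
\end{enumerate}
Then $(X,\langle f_1,f_2\rangle)$ is a Kummer group.
\end{theorem}

This answers, for hyperk\"ahler manifolds of all dimensions, the question on common periodic points that Cantat and Dujardin ask for surfaces \cite[Question 1.18]{CD23}. Unlikely intersection theorems of this type are known for polarized endomorphisms \cite{BD,YZ17}, H\'enon maps \cite{DF} and Markov surfaces \cite{Abb}.

Because Theorem \ref{thm:main} puts no condition on the geometry of $X$, it applies to subvarieties too. An automorphism $f$ of positive entropy of a hyperk\"ahler manifold has nef eigenclasses $\alpha_\pm$ with eigenvalues $d_1(f)^{\pm1}$. Its \emph{null locus} is the union of the positive dimensional subvarieties $V$ with $(\alpha_++\alpha_-)^{\dim V}\cdot V=0$. It is a proper subvariety \cite{CT}.

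\begin{corollary}\label{cor:mm}
Let $X$ be a projective hyperk\"ahler manifold. Suppose $\Gamma\subset\mathrm{Aut}(X)$ has two elements $f_1,f_2$ of positive entropy which do not share an iterate. Then each irreducible component of the Zariski closure of the finite orbits of $\Gamma$ is a point, or lies in the null locus of $f_1$, or has a resolution on which its stabilizer is a Kummer group.
\end{corollary}

\subsection{Examples}

Let $E$ be an elliptic curve and $m\geq2$. The group $\mathrm{SL}_m(\Z)$ acts on $E^m$ and on the blow-up of $E^m/\pm1$ at its singular points. Hypothesis (H1) holds with $\Pi$ the space of real symmetric matrices, any hyperbolic matrix gives (H2), and torsion points have finite orbits. In the same way $\mathrm{SL}_2(\Z)$ is a Kummer group on the generalized Kummer varieties of $E^2$.

On the other hand, a hyperk\"ahler manifold $X$ with no nontrivial birational contraction carries no Kummer group. Indeed, we would have $X=\T/G$, and $\T\to X$ would be \'etale because both canonical bundles are trivial. On such an $X$, condition (a) of Theorem \ref{thm:hk} holds only if $f_1$ and $f_2$ share an iterate.

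\subsection{Outline of the Proof}

We work with the conjugates $g$ of one suitable element of $\Gamma$ and of its inverse. Each has a nef eigenclass $\alpha_g\in\Pi$ and a Green current $T_g$.

\subsubsection{From heights to linear relations}
Dense finite orbits imply that all products $T_{g_1}\wedge\dots\wedge T_{g_k}$ are multiples of one measure $\mu$. This step uses Yuan's method \cite{Yuan} on the total space of a family, in the manner of \cite{Mor,Kuh,Gau,YZ21}. By uniqueness for the Monge--Amp\`ere equation, $\alpha_g\mapsto T_g$ then extends to a \emph{linear} map on $\Pi$. This is an archimedean counterpart of Baragar's canonical vector heights \cite{Bar}.

\subsubsection{From linear relations to regularity}
This is the main new step. Near a typical point, the potential of $T_g$ is almost pluriharmonic along the directions that $g$ does not expand. For a single $g$ this gives no regularity. But all the potentials are components of one function with values in $\Pi^*$, and the conditions together form an elliptic system for that function. We deduce that the potentials are twice differentiable $\mu$-almost everywhere, then that they are smooth on an open set, and finally that they define flat metrics there.

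\subsubsection{From flatness to a torus}
A flat chart extends to a meromorphic map $\C^k\dashrightarrow X$ with a crystallographic symmetry group. Thus the contraction $X\to\T/G$ comes out of the argument, whereas in \cite{Jang} it is constructed first.

Two ideas are borrowed from the theory of a single map. Compactness of flat discs is central in \cite{CDup}. Renormalization and the crystallographic group appear in Berteloot and Loeb's work on Latt\`es maps \cite{BL}.

\subsection{The Hypotheses}

Some condition like (H1) is necessary. A non-Kummer automorphism of positive entropy of a projective K3 surface generates a group which satisfies (H2) and has Zariski dense finite orbits. Hypothesis (H2) enters only in Proposition \ref{prop:flat}, and we do not know whether it can be dropped. We also do not decide whether equality of the measures of maximal entropy of $f_1$ and $f_2$ would suffice in Theorem \ref{thm:hk}.

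\subsection{Contents of the Paper}

Section \ref{sec:prelim} introduces the eigenclasses and Green currents, and proves the tools used later. Section \ref{sec:heights} contains the arithmetic. Section \ref{sec:reg} proves regularity and flatness. Section \ref{sec:proof} constructs the torus and concludes.

\section{Preliminaries on Eigenclasses and their Green Currents}\label{sec:prelim}

We assume (H1) from now on, and fix a K\"ahler form $\omega$ in an ample class. We identify real $(1,1)$-forms with Hermitian forms, so that $dd^c$ of the function $z\mapsto Q(z)$ is $Q$.

\subsection{The Eigenclasses}

A linear map is \emph{proximal} if it has only one eigenvalue of largest modulus, counted with multiplicity. The nef classes of $\Pi$ form an invariant convex cone which spans $\Pi$ and contains no line. An irreducible group preserving such a cone has a proximal element \cite[Proposition 1.1]{Ben}, and this applies to $\Pi^*$ as well. A group acting strongly irreducibly on two spaces, with a proximal element on each, has an element that is proximal on both \cite[Chapter 6]{BQ}. So there is $g_0\in\Gamma$ such that $g_0$ and $g_0^{-1}$ are both proximal on $\Pi$.

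Let $\cG$ be the set of conjugates of $g_0^{\pm1}$ in $\Gamma$. For $g\in\cG$ there are $\lambda_g>0$, a nef class $\alpha_g\in\Pi$ and a linear form $\ell_g$ with $\ell_g(\alpha_g)=1$, such that
\begin{equation}\label{eq:prox}
\lambda_g^{-N}(g^N)^*\delta\longrightarrow\ell_g(\delta)\,\alpha_g\qquad(\delta\in\Pi,\ N\to\infty).
\end{equation}
Since $\Pi$ contains a big class, the norms of $\gamma^*$ on $N^1(X)$ and on $\Pi$ are comparable, uniformly in $\gamma\in\Gamma$. Hence $\lambda_g=d_1(g)$, and $\lambda_g^{-N}(g^N)^*$ is bounded on $N^1(X)$. Also $\lambda_g>1$, because $g^*$ has determinant $\pm1$ on $N^1(X)$ and has eigenvalues of different moduli.

The group $\Gamma$ permutes the rays $\R_{>0}\alpha_g$, so these span $\Pi$. Let $\cC\subset\Pi$ be the interior of their convex hull. It is an invariant cone of big and nef classes, on which each $\ell_g$ is positive. We fix $\beta\in\cC$.

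\begin{lemma}\label{lem:ell}
There is a finite set $\cG_0=\cG_0^{-1}\subset\cG$, whose classes $\alpha_g$ span $\Pi$, with the following property. Let $F_g\subset\C^k$, for $g\in\cG_0$, be complex subspaces with $F_g+F_{g^{-1}}=\C^k$. Let $\Delta_g$ be the Laplacian along $F_g$. Then the operator
\[Pv=\big(\Delta_g\,v(\alpha_g)\big)_{g\in\cG_0},\qquad v\colon\C^k\to\Pi^*,\]
has injective symbol.
\end{lemma}
\begin{proof}
Let $0\ne v\in\Pi^*$. By strong irreducibility, the two regular functions $\gamma\mapsto v(\gamma^*\alpha_{g_0^{\pm1}})$ are nonzero on the identity component of the Zariski closure of $\Gamma$ in $\mathrm{GL}(\Pi)$. So is their product. Thus $v(\alpha_g)v(\alpha_{g^{-1}})\neq0$ for some $g\in\cG$. By compactness of the sphere of $\Pi^*$, a finite symmetric set $\cG_0$ serves for all $v$. A nonzero real covector $\zeta$ cannot vanish on both $F_g$ and $F_{g^{-1}}$, so the symbol at $\zeta$ does not kill $v$.
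\end{proof}

\subsection{Green Currents}

The following construction is standard \cite{DS}. Let $g\in\cG$ and let $\theta$ be a smooth form in $\alpha_g$. Write $\lambda_g^{-1}g^*\theta=\theta+dd^cw$, and set
\begin{equation}\label{eq:green}
T_g=\theta+dd^c\sum_{n\geq0}\lambda_g^{-n}\,w\circ g^n.
\end{equation}
This is the only current in $\alpha_g$ with continuous potentials and $g^*T_g=\lambda_gT_g$. Its potentials are H\"older continuous because $g$ is Lipschitz.

It is also positive. For $\eps>0$ choose a K\"ahler form $\theta+\eps\omega+dd^cw_\eps$ and apply $\lambda_g^{-N}(g^N)^*$. In the limit, $T_g+\eps R\geq0$ for a current $R$ whose mass is bounded independently of $\eps$.

Products of such currents are taken in the sense of Bedford--Taylor \cite{BT}. They are continuous under uniform convergence of potentials, and they give no mass to proper subvarieties. The link between the two halves of the paper is the following condition.
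\begin{itemize}
\item[(M)] There is a probability measure $\mu$ such that, for all $g_1,\dots,g_k\in\cG$,
\[T_{g_1}\wedge\dots\wedge T_{g_k}=(\alpha_{g_1}\cdots\alpha_{g_k})\,\mu.\]
\end{itemize}

\begin{theorem}\label{thm:an}
If \textup{(H1)}, \textup{(H2)} and \textup{(M)} hold, then $(X,\Gamma)$ is a Kummer group.
\end{theorem}

We prove this in Sections \ref{sec:reg} and \ref{sec:proof}.

\subsection{A Schwarz Lemma}

\begin{lemma}\label{lem:schwarz}
Let $T$ be a closed positive $(1,1)$-current with continuous potentials, in a big class of $N^1(X)$. There is a proper subvariety $Z\subset X$ with the following property. Let $\varphi$ be a holomorphic map from the unit ball of $\C^m$ to $X$. Suppose that $\varphi(0)$ lies in a compact set $L\subset X\setminus Z$, and that $\varphi^*T=dd^cw$ with $|w|\le C$. Then $\varphi$ is $C'$-Lipschitz on the ball of radius $\rho$, where $C'$ and $\rho>0$ depend only on $T$, $L$, $C$ and $m$.
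\end{lemma}
\begin{proof}
Kodaira's lemma gives $\eps>0$ and a continuous function $\psi\colon X\to[-\infty,0]$ such that $T+dd^c\psi\geq\eps\omega$ and $Z=\{\psi=-\infty\}$ is a proper subvariety. Restrict $\varphi$ to a line through $0$. The function $w+\psi\circ\varphi$ is bounded above, is bounded below at $0$, and has $dd^c$ at least $\eps\varphi^*\omega$. By Jensen's formula, the $\varphi^*\omega$-area of the disc of radius $r$ is $O(1/|\log r|)$.

For a holomorphic disc of radius $r$ and sufficiently small area $a$, the derivative at the center is $O(\sqrt a/r)$ \cite[Lemma 4.3.1]{MS}. Hence $\varphi$ maps a ball of definite radius into a coordinate chart. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Linear Families of Hermitian Forms}

Let $V$ be a complex vector space of dimension $k$. Let $\cQ$ be the set of linear maps $Q$ from $\Pi$ to Hermitian forms on $V$ such that $Q$ is positive definite on $\cC$, and $\det Q(\delta)$ is a constant multiple of the intersection number $\delta^k$. The eigenvalues of $Q(\delta)$ relative to $Q(\beta)$ are then determined by the polynomial $(\beta+t\delta)^k$. In particular, the rank $r_g$ of $Q(\alpha_g)$ does not depend on $Q$. For $Q\in\cQ$ and $g\in\cG$, put
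\[N_g=\ker Q(\alpha_g),\qquad E_g=\{v\in V: Q(\delta)(v)=0\text{ for all }\delta\in\ker\ell_g\}.\]
On $E_g$ we have $Q(\delta)=\ell_g(\delta)Q(\alpha_g)$.

\begin{lemma}\label{lem:lin}
Each $E_g$ is a complex subspace, and
\[V=E_g\oplus N_g=N_g+N_{g^{-1}}=\sum_{g'\in\cG}E_{g'}.\]
\end{lemma}
\begin{proof}
We first show that a subgroup of finite index acts trivially on $\cQ/\mathrm{GL}(V)$. For $m\geq1$, define
\[p_m(Q)(\delta_1,\delta_1',\dots,\delta_m,\delta_m')=\prod_i(\delta_i')^k\cdot\mathrm{tr}\prod_iQ(\delta_i')^{-1}Q(\delta_i).\]
By Cramer's rule this is a polynomial on $\Pi^{2m}$. It is bounded independently of $Q$, since $\frac12Q(\beta)\le Q(\delta)\le2Q(\beta)$ for $\delta$ in a fixed neighborhood of $\beta$. A tuple of self-adjoint operators is determined up to unitary equivalence by the traces of its words \cite{Pro}. So the $p_m(Q)$ determine $Q$ modulo $\mathrm{GL}(V)$.

Let $\mathbf G$ be the Zariski closure of $\Gamma$ in $\mathrm{GL}(\Pi)$. It is reductive, by irreducibility. Let $\mathbf G_1$ be the normal algebraic subgroup acting trivially on all the spans of the sets $p_m(\cQ)$. The action of $\Gamma$ on each span is bounded. So the Lie algebra of $\mathbf G_1$ contains the logarithm of the hyperbolic Jordan component of every $g\in\cG$.

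A complementary ideal $\mathfrak c$ commutes with these logarithms, so it preserves every line $\R\alpha_g$. It is therefore diagonalizable over $\R$, hence central, hence scalar by strong irreducibility. As $\mathbf G$ preserves $\delta^k$, we get $\mathfrak c=0$. So the preimage $\Gamma_1\subset\Gamma$ of $\mathbf G_1$ has finite index.

Now fix $Q$. Let $\mathbf H$ be the group of pairs $(\gamma^*,a)\in\mathrm{GL}(\Pi)\times\mathrm{GL}(V)$ with $\gamma\in\Gamma_1$ and $Q(\gamma^*\delta)(av)=Q(\delta)(v)$ for all $\delta,v$. Every $\gamma\in\Gamma_1$ occurs. The unipotent radical of the real Zariski closure of $\mathbf H$ acts trivially on $\Pi$, by irreducibility. It then preserves $Q(\beta)$, so it is trivial. Thus $V$ is a semisimple $\mathbf H$-module. Its submodules are complex, as $\mathbf H$ contains multiplication by $i$.

Let $g\in\cG$ with $g^m\in\Gamma_1$, $m\geq1$. Put $b=(g^m)^*$, $\lambda=\lambda_g^m$ and $|v|^2=Q(\beta)(v)$. Choose $(b,a^{-1})\in\mathbf H$. By \eqref{eq:prox},
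\[\lambda^{-n}|a^nv|^2=\lambda^{-n}Q(b^n\beta)(v)\longrightarrow\ell_g(\beta)\,Q(\alpha_g)(v).\]
So $V=E\oplus N_g$, where $a$ is diagonalizable on $E$ with eigenvalues of modulus $\sqrt\lambda$, and has smaller eigenvalues on $N_g$. The same description for $g^{-1}$ and $a^{-1}$ gives $N_g+N_{g^{-1}}=V$.

If $v\in E$ and $\ell_g(\delta)=0$, then $Q(\delta)(v)=Q(b^n\delta)(a^{-n}v)\to0$. Thus $E\subset E_g$. Conversely, if $v\in E_g$, then $|a^{-n}v|^2=\lambda^{-n}|v|^2$, which forces $v\in E$. So $E_g=E$.

Finally, $\sum E_{g'}$ is $\mathbf H$-invariant. An invariant complement is stable under $a$ and meets $E_g$ trivially, so it lies in $N_g$. This holds for every $g$. Thus $Q(\beta)$ vanishes on the complement, which must be zero.
\end{proof}

\subsection{Hyperk\"ahler Manifolds}\label{sec:hk}

Let $X$ be projective hyperk\"ahler. The Beauville--Bogomolov form has signature $(1,*)$ on $N^1(X)$, and $\mathrm{Aut}(X)$ acts properly on the associated hyperbolic space. An automorphism $f$ of positive entropy is loxodromic. Its nef eigenclasses $\alpha_\pm$ have big sum, and $d_j(f)=d_1(f)^{\min(j,k-j)}$; see \cite{Og} and \cite[\S2]{Jang}.

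\begin{lemma}\label{lem:hk}
If $\Gamma\subset\mathrm{Aut}(X)$ has two elements of positive entropy which do not share an iterate, then \textup{(H1)} and \textup{(H2)} hold, with $\Pi$ the span of the limit set.
\end{lemma}
\begin{proof}
The formula for $d_j$ gives (H2). In a properly acting group, two loxodromic elements with a common fixed point share an iterate. So $\Gamma$ is non-elementary, and $\Pi$ is a nondegenerate subspace containing $\alpha_++\alpha_-$.

A subgroup of finite index has the same limit set and acts minimally on it. The repelling points of its loxodromic elements are dense there. A nonzero invariant subspace of $\Pi$ is therefore not orthogonal to one of these points. By iteration it contains the corresponding attracting point, hence the whole limit set.
\end{proof}

\section{Analysis on Heights}\label{sec:heights}

The aim of this section is the following statement.

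\begin{proposition}\label{prop:M}
Condition \textup{(M)} holds under the assumptions of Theorem \ref{thm:main}. It also holds for $\Gamma=\langle f_1,f_2\rangle$ under the assumptions of Theorem \ref{thm:hk}.
\end{proposition}

\subsection{Arithmetic Setup}

The measure in (M) can only be the normalization of $(\sum_{g\in\cG_0}T_g)^k$. So we may verify (M) within one finitely generated subgroup $\Gamma'\supset\cG_0$ at a time.

Choose a finitely generated field $K\subset\C$, containing $i$, over which $X$, $\Gamma'$ and divisors spanning $N^1(X)$ are defined. Let $F$ be the algebraic closure of $\Q$ in $K$. Spreading out gives a smooth projective family $\pi\colon\cX\to S$ over a smooth $F$-variety $S$ with function field $K$, and $\Gamma'$ acts on its fibers. Put $d=\dim S$ and $e=k+d$. Call $s\in S(\C)$ \emph{general} if it lies over the generic point of $S$. Then $X$ is the fiber over a general point $s_0$, and every general fiber $X_s$ is a conjugate of $X$. We shrink $S$ when convenient.

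Let $\cP$ be the real vector space spanned by nef adelic line bundles \cite{Zh} on projective birational models of $\cX$, identified under pullback. Here a nef bundle is a uniform limit of nef Hermitian $\Q$-line bundles. We also call nonnegative combinations of these nef. The group $\Gamma'$ acts on $\cP$ and preserves nefness.

Each $L\in\cP$ has a height $h_L$, defined on the $\overline\Q$-points of a dense open set. Let $\mathbf 1$ be the trivial bundle with constant height $1$. We normalize arithmetic intersection numbers so that $L_1\cdots L_e\cdot\mathbf 1$ is the geometric intersection number $\deg(L_1\cdots L_e)$. Intersection numbers of nef elements are nonnegative.

\begin{extTheorem}[Yuan {\cite[Theorem 2.2]{Yuan}}]
If $B,B'$ are nef and $B^{e+1}>(e+1)B^e\cdot B'$, then $h_{B-B'}\geq0$ outside a proper closed subset.
\end{extTheorem}

The cited theorem is for ample Hermitian bundles. It extends to our setting by approximation, because the inequality is strict.

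We fix two nef elements. The first, $A$, has an ample underlying bundle on a compactification of $\cX$. For the second, take an \'etale map $S\to(\mathbb P^1)^d$ and a Latt\`es map of $\mathbb P^1$ defined over $\Q$. Let $H$ be the pullback to $\cX$ of $\mathcal O(1,\dots,1)$ with the canonical metric of that map. The points of $S(\overline\Q)$ with $h_H=0$ are Zariski dense. The measure $\nu=c_1(H)^d$ has full support in $S(\C)$ and is carried by general points. If $d=0$, then $H=0$ and $\nu$ is a point mass.

\subsection{Equidistribution}

A sequence $x_i\in\cX(\overline\Q)$ is \emph{generic} if it eventually leaves every proper closed subset. Suppose that $(x_i)$ is generic and $h_A(x_i)$ is bounded. Every $L\in\cP$ satisfies $|h_L|\le C_L(1+h_A)$ on a dense open set. So a limit along a fixed nonprincipal ultrafilter defines a linear form
\[h_\infty(L)=\lim_ih_L(x_i)\qquad(L\in\cP).\]
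A sequence of nef elements $M_n$ is \emph{geometrically bounded} if one fixed divisor dominates all their underlying divisors, in the pseudoeffective order on birational models. It is \emph{small} if in addition $h_\infty(M_n)\to0$. The next lemma is a variant of the equidistribution theorems of \cite{Yuan,Gau}.

\begin{lemma}\label{lem:equi}
If $(M_{1,n}),\dots,(M_{e,n})$ are small and $L\in\cP$, then
\[M_{1,n}\cdots M_{e,n}\cdot L-h_\infty(L)\deg(M_{1,n}\cdots M_{e,n})\longrightarrow0.\]
\end{lemma}
\begin{proof}
By polarization we may assume that all the sequences equal $(M_n)$. It suffices to show that $h_\infty(L)<0$ implies $\limsup M_n^e\cdot L\le0$. Indeed, we can then apply this to $\pm(L-h_\infty(L)\mathbf 1)-\eps\mathbf 1$.

Write $L=B-B'$ with $B,B'$ nef, and put $D_n=M_n+B+B'$. Yuan's theorem, for $D_n$ and multiples of $\mathbf 1$, gives $D_n^{e+1}\le(e+1)\deg(D_n^e)\,h_\infty(D_n)$. So all mixed intersection numbers of $M_n,B,B'$ are bounded.

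For $0<t<1$ and large $n$ we have $h_\infty(M_n+tL)<0$. Yuan's theorem then yields $(M_n+tB)^{e+1}\le(e+1)(M_n+tB)^e\cdot tB'$. Expanding, and using $M_n^{e+1}\geq0$, we get $M_n^e\cdot L\le Ct$. Let $t\to0$.
\end{proof}

\subsection{Bounds along Orbits}

Call $g\in\Gamma'$ \emph{tame} if $\lambda=d_1(g)>1$ and $\lambda^{-n}(g^n)^*$ is bounded on $N^1(X)$ for $n\geq0$. Elements of $\cG$ are tame. So are automorphisms of positive entropy of a hyperk\"ahler manifold.

\begin{lemma}\label{lem:tate}
\begin{enumerate}[(a)]
\item Let $g$ be tame. Let $D$ be nef, on a model whose generic fiber over $S$ is $X_K$. Then $d_1(g)^{-n}(g^n)^*D$ is geometrically bounded.
\item Let $g_1,\dots,g_m$ be tame, and suppose $g_j^*\alpha_j=d_1(g_j)\alpha_j$ with $\sum\alpha_j$ big. Then, outside a proper closed subset, $h_A$ is bounded on the points which have $h_H=0$ and are periodic under every $g_j$.
\end{enumerate}
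\end{lemma}
\begin{proof}
The space $\mathrm{Pic}(X_K)\otimes\R$ has finite dimension, by the Mordell--Weil--N\'eron theorem. The eigenvalues of $g^*$ on its numerically trivial part occur in $H^1(X,\C)$, so they have modulus at most $\sqrt\lambda$. Hence $\lambda^{-n}(g^n)^*$ is bounded on this space, and eigenclasses for $\lambda$ lift to eigenvectors.

An $\R$-divisor that is trivial on the generic fiber is equivalent to one lying between $-\pi^*B$ and $\pi^*B$, for some effective divisor $B$ on a compactification of $S$. Such bounds are preserved by $g^*$.

For (a), extend a basis of $\mathrm{Pic}(X_K)\otimes\R$ to divisors $D_i$. Then $g^*D_i\sim\sum a_{ij}D_j+V_i$ with $\pm V_i\le\pi^*B$. By iteration, $(g^n)^*D_i$ is a combination of the $D_j$ with coefficients $O(\lambda^n)$, plus a divisor bounded by $C\sum_{j<n}\lambda^j\,\pi^*B$. This proves (a).

For (b), lift $\alpha_j$ to an eigenvector and extend it to an $\R$-divisor $L_j$. As in \cite{CS}, the same bound by $\pi^*B$ gives
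\[|h_{L_j}\circ g_j-d_1(g_j)h_{L_j}|\le C(1+h_H)\]
over a dense open subset of $S$. Taking the maximum over a periodic orbit shows that $|h_{L_j}|$ is bounded on the points in question. For large $c$ the divisor $\sum L_j+cH$ is big, so its height controls $h_A$ outside a proper closed subset.
\end{proof}

\begin{lemma}\label{lem:seq}
In both cases of Proposition \ref{prop:M}, there is a generic sequence with $h_H(x_i)=0$, with $h_A(x_i)$ bounded, and with
\begin{equation}\label{eq:B}
\sup_{\gamma\in\Gamma'}h_\infty(\gamma^*A)<\infty.
\end{equation}
\end{lemma}
\begin{proof}
Consider Theorem \ref{thm:main} first. The fixed loci of the finite index subgroups of $\Gamma'$ are defined over $K$, and their union is Zariski dense in $X_K$. In the closure of each of them in $\cX$, the algebraic points with $h_H=0$ are dense. A diagonal argument gives a generic sequence of points with $h_H=0$ and finite $\Gamma'$-orbits. For each $\gamma\in\Gamma'$, the sequence $\gamma(x_i)$ has the same properties. So Lemma \ref{lem:tate}(b), applied to $\cG_0$, gives \eqref{eq:B}.

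For Theorem \ref{thm:hk}, take $\Gamma'=\Gamma$. We first find one generic sequence for which \eqref{eq:B} holds for each of the groups $\langle f_1\rangle$ and $\langle f_2\rangle$. In case (a), use common periodic points as above, and apply Lemma \ref{lem:tate}(b) to $f_j^{\pm1}$. In case (b), take $d=0$ and $(\hat h_{f_1}+\hat h_{f_2})(x_i)\to0$. For $f=f_j$ we have $\hat h_f\circ f^n\le d_1(f)^{|n|}\hat h_f$. Also $h_A\le C(1+\hat h_f)$ on a dense open set, because $\hat h_f$ is a Weil height of a big class. These two inequalities give the bound.

Now let $f=f_j$ and $M_n=d_1(f)^{-n}\big((f^n)^*A+(f^{-n})^*A\big)$. This sequence is small, and so is the constant sequence $H$. The class of $M_n$ on $X$ tends to a big and nef class, so $\deg(M_n^kH^d)$ has a positive limit. By Lemma \ref{lem:equi},
\[h_\infty(L)=\lim_n\frac{M_n^k\cdot H^d\cdot L}{\deg(M_n^kH^d)}\qquad(L\in\cP).\]
The same formula holds for $h_\infty\circ f^*$, which is the linear form attached to the sequence $f(x_i)$. So $h_\infty$ is invariant under $f_1$ and $f_2$, hence under $\Gamma$. This gives \eqref{eq:B}.
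\end{proof}

\subsection{Proportionality of the Products}

\begin{proof}[Proof of Proposition \ref{prop:M}]
Use the sequence of Lemma \ref{lem:seq}. Let $g_1,\dots,g_k\in\cG\cap\Gamma'$ and $\eps>0$. Choose ample $\Q$-divisors on $X_K$ whose classes exceed $\alpha_{g_j}$ by ample classes of norm at most $\eps$. Projective embeddings and Fubini--Study metrics extend them to nef elements $D_j$. By Lemma \ref{lem:tate}(a) and \eqref{eq:B}, the sequences $M_{j,n}=\lambda_{g_j}^{-n}(g_j^n)^*D_j$ are small.

Let $T_{j,s}$ be the Green current of $g_j$ on a general fiber $X_s$. On that fiber,
\[c_1(M_{j,n})=T_{j,s}+R_{j,n}+dd^cw_{j,n},\]
where $R_{j,n}$ is a K\"ahler form whose class is $O(\eps)$, and $w_{j,n}\to0$ uniformly. Integration by parts shows that the terms $dd^cw_{j,n}$ do not affect the weak limits of the product over $j$. The terms involving some $R_{j,n}$ are positive, with total mass $O(\eps)$.

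A smooth function $\phi$ with compact support in $\cX(\C)$ defines a metric on the trivial bundle, hence an element $L_\phi\in\cP$. Up to a fixed positive factor,
\[M_{1,n}\cdots M_{k,n}\cdot H^d\cdot L_\phi=\int_{S(\C)}\Big(\int_{X_s}\phi\,\bigwedge_jc_1(M_{j,n})\Big)d\nu(s).\]
The inner integrals are uniformly bounded. Apply Lemma \ref{lem:equi}, letting $n\to\infty$ and then $\eps\to0$. We obtain
\[\int_{S(\C)}\Big(\int_{X_s}\phi\,T_{1,s}\wedge\dots\wedge T_{k,s}\Big)d\nu(s)=(\alpha_{g_1}\cdots\alpha_{g_k})\,c\,h_\infty(L_\phi),\]
with $c$ independent of the $g_j$.

After shrinking $S$, the eigenvector lifting $\alpha_{g_j}$ is an eigenvector in $\mathrm{Pic}(\cX)\otimes\R$. Then \eqref{eq:green} gives potentials that are continuous on $\cX(\C)$. So the inner integral is continuous on the set of general $s$. Multiply $\phi$ by functions on $S(\C)$ that concentrate at $s_0\in\mathrm{supp}\,\nu$. We find that the products on $X=X_{s_0}$ are proportional to one another, in the ratios of their masses. This is (M).
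\end{proof}

\section{Regularity and Flatness of the Green Currents}\label{sec:reg}

In this section we assume (H1) and (M).

\subsection{The Linear Family}

\begin{lemma}\label{lem:family}
The assignment $\alpha_g\mapsto T_g$ extends to a linear map $\delta\mapsto T(\delta)$ on $\Pi$. It satisfies $\gamma^*T(\delta)=T(\gamma^*\delta)$ for $\gamma\in\Gamma$. For $\delta\in\cC$ we have $T(\delta)\geq0$ and $T(\delta)^k=(\delta^k)\mu$. The measure $\mu$ is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
Write a linear relation as $\sum a_g\alpha_g=\sum b_g\alpha_g$ with $a_g,b_g\geq0$. Adding the same terms to both sides, we may assume that this class is big. By (M), the currents $\sum a_gT_g$ and $\sum b_gT_g$ have the same Monge--Amp\`ere measure, and it has full mass. In a big class, a closed positive current of full mass is determined by this measure \cite[Theorem A]{BEGZ}. So the two currents agree, and $T$ is well defined. Equivariance holds on the $\alpha_g$ by the uniqueness of Green currents. The other assertions follow.
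\end{proof}

In a chart we write $T(\delta)=dd^cu(\delta)$, where $u$ takes values in $\Pi^*$ and is H\"older continuous, of exponent $\theta$ say. Let $Z$ be the subvariety given by Lemma \ref{lem:schwarz} for $T(\beta)$. Then $\mu(Z)=0$. The image of $\Gamma$ in $\mathrm{GL}(\Pi)$ is countable, so statements that hold almost everywhere will be needed for only countably many $g\in\cG$.

\subsection{Second Order Expansions}

\begin{proposition}\label{prop:taylor}
At $\mu$-almost every point, $u$ has a Taylor expansion of order two.
\end{proposition}
\begin{proof}
Take $x\notin Z$ typical for the theorems of Oseledets, Birkhoff, Kingman and Poincar\'e, for each $g\in\cG_0$. No ergodicity is needed. Use a chart centered at $x$, with balls $B_r$. Let $\chi_g$ be the top Lyapunov exponent of $g$ at $x$. Let $F_g\subset T_xX=\C^k$ be the sum of the Oseledets spaces with exponent $\le0$. Then $F_g+F_{g^{-1}}=\C^k$. Let $s_0>0$ be the minimum of $2$ and of the numbers $\log\lambda_g/\chi_g$ with $\chi_g>0$.

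\smallskip
\emph{Step 1. There is $s>s_0$ such that, for $g\in\cG_0$ and small $r$,
\begin{equation}\label{eq:almost}
\Delta_gu(\alpha_g)=\Delta_ge_{g,r}\ \text{ on }B_r,\qquad|e_{g,r}|\le Cr^s.
\end{equation}}

Put $\chi=\log\lambda_g/s_0$, so that $\chi>0$ and $\chi\geq\chi_g$. Fix $\eps>0$. For large $m$, the Birkhoff average at $x$ of $a_m=\frac1m\log\|Dg^m\|$ is less than $\chi+\eps/3$. We have $\log\|D_yg^n\|\le C_m+\sum_{i<n}a_m(g^iy)$, and $a_m$ is uniformly continuous. Therefore
\begin{equation}\label{eq:lip}
\|D_{g^jy}\,g^{n-j}\|\le Ce^{(n-j)\chi+\eps n}\qquad(0\le j\le n),
\end{equation}
provided the orbit of $y$ stays within a fixed small distance of that of $x$ before time $n$.

Let $N$ be the largest integer with $re^{N(\chi+2\eps)}\le1$. For small $r$, induction on $n$ using \eqref{eq:lip} shows that $g^n(B_r)$ has diameter $O(e^{-\eps N})$ for all $n\le N$. So \eqref{eq:lip} applies on $B_r$ with $n=N$.

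The $C^2$ norm of $g^j$ grows at most exponentially, and $r\le e^{-N\chi}$. So there is $\eta\in(0,1)$, independent of $\eps$, such that $r\|g^j\|_{C^2}\le1$ for $j=\lfloor\eta N\rfloor$. For $y\in B_r$ and a unit vector $v\in F_g$, it follows that
\[|D_yg^j(v)|\le|D_xg^j(v)|+C\le Ce^{\eps N}.\]
Together with \eqref{eq:lip}, this shows that $g^N$ maps each slice of $B_r$ parallel to $F_g$ to a set of diameter $O(e^{-\eta\chi N})$.

On $B_r$, the function $u(\alpha_g)$ is the sum of a pluriharmonic function and $\lambda_g^{-N}u'\circ g^N$, where $u'$ is one of finitely many local potentials of $T_g$. The oscillation of the second term on each slice is at most
\[C\lambda_g^{-N}e^{-\theta\eta\chi N}\le Cr^{(s_0+\theta\eta)\chi/(\chi+2\eps)}.\]
The exponent exceeds $s_0$ when $\eps$ is small. Take for $e_{g,r}$ the second term minus its value at the center of the slice.

\smallskip
\emph{Step 2. There are $s'>s_0$ and a polynomial $q$ of degree less than $s'$ with $u=q+O(|z|^{s'})$. If $s_0<2$, we can take $s'<2$.}

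Decrease $s$ so that $s<\lfloor s_0\rfloor+1$. Let $P$ be the operator of Lemma \ref{lem:ell}, and define
\[v_r=u-(P^*P)^{-1}P^*\big(\Delta_g(1_{B_r}e_{g,r})\big)_g.\]
The operator applied to the functions $1_{B_r}e_{g,r}$ is a Fourier multiplier, homogeneous of degree zero and smooth away from the origin. It is bounded on $L^p$ for $1<p<\infty$. So the $L^p$ mean of $u-v_r$ on $B_r$ is $O(r^s)$. By \eqref{eq:almost}, $v_r$ solves the elliptic system $P^*Pv_r=0$ on $B_r$.

Interior estimates bound the derivatives of order $j$ of $v_r-v_{r/2}$ by $Cr^{s-j}$ on $B_{r/4}$. Sum these bounds over dyadic radii. The Taylor polynomials of degree $\lfloor s\rfloor$ of $v_r$ at $0$ converge to a polynomial $q$, and the $L^p$ mean of $u-q$ on $B_r$ is $O(r^s)$.

Suppose $|u-q|=M$ at a point of $B_{r/2}$. Then $|u-q|\geq M/2$ on a ball of radius $\min(r/2,cM^{1/\theta})$. Hence $M\le Cr^s$ or $M^{1+2k/(p\theta)}\le Cr^{s}$. Taking $p$ large proves the claim for any $s'\in(s_0,s)$.

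\smallskip
\emph{Step 3. We have $s_0=2$.}

Otherwise $q$ is affine, and $\chi_g=\log\lambda_g/s_0$ for some $g\in\cG_0$. The function $(u-q)((g^N)^*\beta)$ is a potential of $(g^N)^*T(\beta)$. On the ball of radius $\lambda_g^{-N/s'}$ it is bounded independently of $N$. For infinitely many $N$, the point $g^Nx$ lies in a fixed compact subset of $X\setminus Z$. For these $N$, Lemma \ref{lem:schwarz} gives $\|D_xg^N\|\le C\lambda_g^{N/s'}$. Thus $\chi_g\le\log\lambda_g/s'$, which contradicts $s'>s_0$.
\end{proof}

Let $R$ be the set of all points where $u$ has an expansion of order two. At $x\in R$ we write
\[u(\delta)(z)=(\text{pluriharmonic})+Q_x(\delta)(z)+o(|z|^2),\]
with $Q_x(\delta)$ a Hermitian form on $T_xX$. The set $R$ is $\Gamma$-invariant, and
\begin{equation}\label{eq:equiv}
Q_x(\gamma^*\delta)=(D_x\gamma)^*Q_{\gamma x}(\delta).
\end{equation}

Rescale at $x\in R$ and use $T(\delta)^k=(\delta^k)\mu$. The rescalings of $\mu$ converge to $\varrho(x)$ times Lebesgue measure, where $\varrho(x)<\infty$ and $\det Q_x(\delta)=c\,\varrho(x)\,\delta^k$. A measure whose density is finite at almost all of its points is absolutely continuous. So $\mu$ is absolutely continuous, and the invariant set $R^+=\{x\in R:\varrho(x)>0\}$ has full $\mu$-measure.

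For $x\in R^+$ we have $Q_x\in\cQ$, so Lemma \ref{lem:lin} gives subspaces $E_g(x)$ and $N_g(x)$. Put $\Sigma=\mathrm{supp}\,\mu$. The convergence of the rescalings also gives
\begin{equation}\label{eq:dense}
\mathrm{dist}(y,\Sigma)=o(\mathrm{dist}(y,x))\qquad\text{as }y\to x\in R^+.
\end{equation}

\subsection{Flat Balls}

A \emph{$g$-ball} at $y$ is a holomorphic map $\varphi$ from a ball of $\C^{r_g}$ centered at $0$ to $X$, with image in $\Sigma$, such that $\varphi(0)=y$ and
\[\varphi^*T(\delta)=\ell_g(\delta)\,dd^c|z|^2\qquad(\delta\in\Pi).\]

\begin{lemma}\label{lem:balls}
Let $g\in\cG$. There is a $g$-ball $\varphi_y$ at every $y\in\Sigma\setminus Z$. Its radius and Lipschitz constant are uniform for $y$ in compact subsets of $X\setminus Z$. If $y\to x\in R^+\setminus Z$, then every limit of $D_0\varphi_y$ is an isometry onto $(E_g(x),Q_x(\alpha_g))$.
\end{lemma}
\begin{proof}
By Egorov's theorem and recurrence, for almost every $x$ there are infinitely many $N$ such that the points $x_N=g^{-N}x$ lie in a subset of one chart on which the expansion of $u$ and \eqref{eq:dense} are uniform, and on which $Q(\beta)$ is comparable to $\omega$. The eigenvalues of $Q(\alpha_g)$ relative to $Q(\beta)$ are constant. So there are linear maps $a_N$, bounded and with bounded inverses, such that $Q_{x_N}(\alpha_g)(a_Nz)=\sum_{i\le r_g}|z_i|^2$. Put
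\[\Psi_N(z)=g^N\big(x_N+\lambda_g^{-N/2}a_Nz\big),\qquad|z|<1.\]
By \eqref{eq:prox}, the current $\Psi_N^*T(\delta)$ has a potential $\ell_g(\delta)\sum_{i\le r_g}|z_i|^2+o(1)$. Since $\Psi_N(0)=x$, Lemma \ref{lem:schwarz} gives a subsequential limit $\Psi$ on a ball of uniform radius, with a uniform Lipschitz constant. It takes values in $\Sigma$, by \eqref{eq:dense} and the invariance of $\Sigma$. Its restriction to $\C^{r_g}$ is a $g$-ball at $x$.

Such points $x$ are dense in $\Sigma$. Passing to limits gives $g$-balls at all points of $\Sigma\setminus Z$. Finally, let $\varphi$ be any $g$-ball at a point $y\in R$. Comparison of Taylor expansions gives
\begin{equation}\label{eq:iso}
(D_0\varphi)^*Q_y(\delta)=\ell_g(\delta)|z|^2.
\end{equation}
Applied to a limit of the $\varphi_y$, this proves the last assertion, because $\dim E_g(x)=r_g$.
\end{proof}

\subsection{Smoothness on an Open Set}

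\begin{proposition}\label{prop:smooth}
On some nonempty open set, all the $T(\delta)$ are smooth and $T(\beta)$ is a K\"ahler form.
\end{proposition}
\begin{proof}
Fix a typical point $x\in R^+\setminus Z$. By recurrence, for each $g$ there is a sequence $N\to\infty$ along which
\begin{equation}\label{eq:rec}
g^Nx\to x\quad\text{and}\quad Q_{g^Nx}(\beta)\geq c\,\omega,\qquad c>0.
\end{equation}
By Lemma \ref{lem:lin} we can choose coordinates in which each coordinate vector $\partial_j$ lies in some $E_{g_j}(x)$. Let $\eta>0$ be small. By Lemma \ref{lem:balls} there is a ball $B^\eta$ around $x$ with the following property. Through each $y\in\Sigma\cap B^\eta$ pass $k$ holomorphic discs contained in $\Sigma$. Their tangent vectors $v_j(y)$ satisfy $|v_j(y)-\partial_j|\le\eta$. On each of them $T(\beta)$ pulls back to a constant form, of uniformly bounded size.

\smallskip
\emph{Step 1. The set $\Sigma$ contains a neighborhood of $x$.}

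Otherwise take $y'\notin\Sigma$ near $x$, and a point $y\in\Sigma$ nearest to $y'$. All the discs at $y$ are tangent to the sphere centered at $y'$. This is impossible, since the $v_j(y)$ span $\C^k$.

\smallskip
\emph{Step 2. The current $T(\beta)$ has bounded coefficients near $x$.}

Let $w=u(\beta)$. If a $C^2$ function $\phi$ touches $w$ from below at $y$, restriction to the discs gives $\sum_jdd^c\phi(v_j(y))\le C$. If it touches from above, then $dd^c\phi\geq0$ at $y$. Both statements remain true after subtracting a pluriharmonic function from $w$. The operator $\sum_jdd^c\phi(v_j(y))$ is within $O(\eta)$ of a fixed multiple of the Laplacian. So $w$ satisfies two uniformly elliptic viscosity inequalities, and the Krylov--Safonov interior H\"older estimate applies \cite[Proposition 4.10]{CC}.

Let $m(y,r)$ be the uniform distance from $w$ to the pluriharmonic functions on $B(y,r)$. We claim that, for some $\eta$ and $C_1$,
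\[m(y,r/2)\le\tfrac18m(y,r)+C_1r^2\qquad\text{whenever }B(y,r)\subset\Sigma\cap B^\eta.\]
If not, take counterexamples with $\eta\to0$ and $C_1\to\infty$. Then $r^2/m(y,r)\to0$. Subtract an almost best pluriharmonic approximation, divide by $m(y,r)$, and rescale to the unit ball. By the H\"older estimate, a subsequence converges locally uniformly. The limit is plurisubharmonic, and superharmonic in the viscosity sense. So it is pluriharmonic. Then $m(y,r/2)/m(y,r)\to0$, a contradiction.

Iterating the claim gives $m(y,r)\le Cr^2$ near $x$. So $T(\beta)$ has mass $O(r^{2k})$ on balls of radius $r$, and hence is bounded. Since $\pm T(\delta)\le C_\delta T(\beta)$, every $T(\delta)$ is bounded. Thus $u\in W^{2,p}$ near $x$ for all $p<\infty$, and $R$ has full Lebesgue measure there.

\smallskip
\emph{Step 3. We have $Q_y\to Q_x$ as $y\to x$ in $R$.}

Let $g\in\cG_0$, and let $Q'\geq0$ be a limit of the bounded forms $Q_y(\alpha_g)$. By \eqref{eq:iso} and Lemma \ref{lem:balls}, $Q'=Q_x(\alpha_g)$ on $E_g(x)$. Fix a large $N$ as in \eqref{eq:rec}. Applying \eqref{eq:equiv} and Step 2 at the points $g^Ny$, we get
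\[Q'\le C\lambda_g^{-N}\big((g^N)^*\omega\big)_x\le C'\,Q_x\big(\lambda_g^{-N}(g^N)^*\beta\big),\]
with $C'$ independent of $N$. As $N\to\infty$, this shows that $Q'$ vanishes on $N_g(x)$. So $Q'=Q_x(\alpha_g)$. These classes $\alpha_g$ span $\Pi$, which proves the step.

\smallskip
\emph{Step 4. The function $u$ is smooth near $x$.}

By Step 3, points $y\in R$ near $x$ lie in $R^+$. So $Q_y(\alpha_g)$ has rank $r_g$. For a Hermitian form $J$ near $Q_x(\alpha_g)$, written in blocks along $E_g(x)\oplus N_g(x)$, put
\[\sigma_g(J)=\mathrm{tr}\big(J_{NN}-J_{NE}J_{EE}^{-1}J_{EN}\big).\]
This smooth function vanishes on forms of rank $r_g$. Therefore $u$ solves the system
\[\sigma_g\big(dd^cu(\alpha_g)\big)=0\qquad(g\in\cG_0)\]
almost everywhere near $x$. Its linearization at $Q_x$ is, up to a constant, the operator $P$ of Lemma \ref{lem:ell} with $F_g=N_g(x)$. By Lemma \ref{lem:lin} its symbol is injective. So $\|D^2v\|_p\le C_p\|Pv\|_p$ for $v$ with compact support.

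Fix $p>2k$. By Step 3, on a small ball the difference quotients $v$ of $u$ satisfy $|Pv|\le(2C_p)^{-1}|D^2v|$. They are bounded in $W^{1,p}$. After multiplication by a cut-off function, the estimate above bounds them in $W^{2,p}$. So $u\in W^{3,p}\subset C^2$. Differentiating the system and repeating the argument gives $u\in C^\infty$.
\end{proof}

\subsection{Flatness}

Let $U$ be the largest open set with the properties of Proposition \ref{prop:smooth}. On $U$ every $T(\delta)$ with $\delta\in\cC$ is K\"ahler, so $U$ is $\Gamma$-invariant. The measure $\mu$ is a smooth volume form on it.

\begin{proposition}\label{prop:flat}
Assume \textup{(H2)}. Each point of $U$ has a holomorphic chart in which all the $T(\delta)$ have constant coefficients.
\end{proposition}
\begin{proof}
Let $f$ be as in (H2). On $U$, the $j$-th elementary symmetric function of the eigenvalues of $(f^n)^*T(\beta)$ relative to $T(\beta)$ equals
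\[\binom kj\frac{((f^n)^*\beta)^j\cdot\beta^{k-j}}{\beta^k}.\]
This is $d_j(f)^ne^{o(n)}$, because $\beta$ is big and nef. Consider the times at which an orbit returns to a compact subset of $U$. We find that the Lyapunov exponents of $f$ are $\frac12\log(d_j/d_{j-1})$ almost everywhere on $U$. None of them is zero. So each Oseledets direction is contracted in forward or in backward time, and recurrence gives the following principle.
\begin{itemize}
\item[$(*)$] A continuous $f$-invariant seminorm on an $f$-invariant subbundle of $TU$ vanishes.
\end{itemize}

By the Perron--Frobenius theorem for cones, there is $0\neq\alpha\in\overline\cC$ with $f^*\alpha=\lambda\alpha$, where $\lambda=d_1(f)>1$. On $U$ the form $T(\alpha)$ is closed, semipositive and of constant rank. Its kernel $\mathcal F$ is thus a foliation with complex leaves.

Let $I$ be the complex structure on $TU/\mathcal F$, and let $\nabla$ be the Bott connection along the leaves. For $v\in\mathcal F$, measure the endomorphism $\nabla_vI$ with the metric $T(\alpha)$. Since $f$ only scales this metric, the seminorm $v\mapsto|\nabla_vI|$ is $f$-invariant. It vanishes by $(*)$. So the local projections along $\mathcal F$ to holomorphic transversals are holomorphic, and $T(\alpha)$ is locally the pullback of a K\"ahler metric on a transversal.

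The norm of the curvature of that metric is a continuous function $\kappa$ on $U$, with $\kappa\circ f=\kappa/\lambda$. By recurrence, $\kappa=0$. Hence locally $T(\alpha)=dd^c|\zeta|^2$ for a vector-valued holomorphic function $\zeta$.

Choose $\gamma_1,\dots,\gamma_m\in\Gamma$ such that the $\gamma_i^*\alpha$ span $\Pi$. Their sum $\beta'$ lies in $\cC$. Locally we have $T(\gamma_i^*\alpha)=dd^c|\zeta_i|^2$. So $T(\beta')$ is the metric induced by the holomorphic immersion $\iota=(\zeta_1,\dots,\zeta_m)$ into a Euclidean space. Its Ricci form is a negative multiple of the pullback of the Fubini--Study form by the Gauss map of $\iota$.

This Ricci form depends only on the volume form $\mu$, so it is $f$-invariant. It vanishes by $(*)$, and the Gauss map is constant. Thus $\iota$ is a chart with values in an affine subspace, and each $\zeta_i$ is affine in this chart.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:hk}}\label{sec:proof}

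We first finish the proof of Theorem \ref{thm:an}, so we assume (H1), (H2) and (M). By Proposition \ref{prop:flat} and Lemma \ref{lem:lin}, there is a chart $\varphi\colon\mathbb D^k\to U$ such that $\varphi^*T=Q$ is constant and each coordinate vector $\partial_j$ lies in some $E_{g_j}$. Call a local biholomorphism from an open subset of $\C^k$ to $U$ \emph{flat} if it pulls $T$ back to this $Q$.

\subsection{Extension of a Flat Chart}

We use the following extension theorem.

\begin{extTheorem}[Ivashkovich \cite{Iva}]
A meromorphic map from a domain in $\C^k$ to a compact K\"ahler manifold extends meromorphically to the envelope of holomorphy of the domain.
\end{extTheorem}

\begin{lemma}\label{lem:extend}
The chart $\varphi$ extends to a meromorphic map $\Phi\colon\C^k\dashrightarrow X$. The open set $W$ where $\Phi$ is flat has full Lebesgue measure.
\end{lemma}
\begin{proof}
Let $\varphi'$ be any injective flat map on a ball, and let $g=g_j$. For almost every $z$ in the ball, recurrence gives a sequence $N\to\infty$ with $g^{-N}\varphi'(z)\to\varphi'(z)$. The germ $a_N=\varphi'^{-1}\circ g^{-N}\circ\varphi'$ at $z$ pulls $Q(\delta)$ back to $Q((g^{-N})^*\delta)$. So it is affine. Since $\partial_j\in E_g$, it multiplies the $Q(\beta)$-length of $\partial_j$ by $\lambda_g^{-N/2}$. The maps $g^N\circ\varphi'\circ a_N$ therefore extend the germ of $\varphi'$ at $z$, as a flat map, to neighborhoods of arbitrarily large discs in the line $z+\C\partial_j$.

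Apply this to $\varphi$ with $j=1$. We get an extension to a complete Hartogs domain $\Omega_1\supset\mathbb D^k$ over $\mathbb D^{k-1}$, almost all of whose fibers are $\C$. By Hartogs' lemma, holomorphic functions on $\Omega_1$ extend to $\C\times\mathbb D^{k-1}$. Define $\Omega_j$ in the same way for each $j$. These domains meet only in $\mathbb D^k$, so $\varphi$ extends to $\Omega=\bigcup\Omega_j$.

The domain of convergence of a power series is logarithmically convex. So every holomorphic function on $\Omega$ extends to $\C^k$, and Ivashkovich's theorem gives $\Phi$.

By the first paragraph, $W$ contains all coordinate lines through almost every one of its points. As $W\supset\mathbb D^k$, applying Fubini's theorem $k$ times shows that $W$ has full measure.
\end{proof}

\subsection{Construction of the Torus and the Contraction}

\begin{proof}[Proof of Theorem \ref{thm:an}]
Let $\Theta$ be the group of affine automorphisms $a$ of $\C^k$ with $\Phi\circ a=\Phi$. It preserves $Q$ and $W$. It is discrete, because $\Phi$ is injective on $\mathbb D^k$.

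If $z,z'\in W$ have the same image, then the germ of $\Phi^{-1}\circ\Phi$ sending $z$ to $z'$ is an isometry of $Q(\beta)$. So it is affine, and it belongs to $\Theta$. Thus $W/\Theta$ embeds in $X$, and its volume is at most $\int_XT(\beta)^k$.

A discrete group of Euclidean isometries with finite covolume is crystallographic. By Bieberbach's theorem, its translations form a lattice $\Lambda$ of finite index. Put $\T=\C^k/\Lambda$, $G=\Theta/\Lambda$ and $Y=\T/G$. Then $\Phi$ induces a dominant meromorphic map $Y\dashrightarrow X$. It is injective on an open set of full measure, so it is bimeromorphic. In particular $\T$ is Moishezon, hence an abelian variety.

We show that the inverse map $X\dashrightarrow Y$ is a morphism. Take a projective manifold $\widehat X$ with birational morphisms $\sigma\colon\widehat X\to X$ and $\tau\colon\widehat X\to Y$ resolving it. The form $Q(\beta)$ descends to a current $\omega_Y$ on $Y$, with continuous potentials and with positive degree on every curve. The current $\tau^*\omega_Y$ is absolutely continuous, and it equals $\sigma^*T(\beta)$ on an open set of full measure. Therefore $\sigma^*T(\beta)-\tau^*\omega_Y\geq0$.

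This difference has continuous potentials, so it has nonnegative degree on every curve. A curve contracted by $\sigma$ must then be contracted by $\tau$. Since the fibers of $\sigma$ are connected, $\tau$ factors through a morphism $X\to Y$.

Finally, let $\gamma\in\Gamma$. The set $\Phi(W)$ has full measure in $X$, so it meets its image under $\gamma$. This gives a germ of $\Phi^{-1}\circ\gamma\circ\Phi$ which pulls $Q(\beta)$ back to $Q(\gamma^*\beta)$. It is thus an affine map $a_\gamma$, and $\Phi\circ a_\gamma=\gamma\circ\Phi$. This identity shows that $a_\gamma$ normalizes $\Theta$, and hence $\Lambda$. So $a_\gamma$ descends to an affine automorphism of $\T$ which normalizes $G$ and induces $\gamma$.
\end{proof}

\subsection{Conclusion}

Theorem \ref{thm:main} follows from Proposition \ref{prop:M} and Theorem \ref{thm:an}. So does Theorem \ref{thm:hk}, since Lemma \ref{lem:hk} supplies (H1) and (H2).

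\begin{proof}[Proof of Corollary \ref{cor:mm}]
Let $V$ be a component of positive dimension which is not contained in the null locus of $f_1$. Its stabilizer has finite index in $\Gamma$. It acts on a functorial resolution $\widetilde V$ of $V$, with Zariski dense finite orbits.

Let $\alpha_\pm$ be the eigenclasses of $f_1$. Their sum is big and nef on $\widetilde V$. By Lemma \ref{lem:hk}, the pullback $\Pi\to N^1(\widetilde V)$ is then injective, and (H1) holds on $\widetilde V$.

Let $f$ be a positive power of $f_1$ preserving $V$, with eigenvalues $\lambda^{\pm1}$ on $\alpha_\pm$. By invariance, $\alpha_+^a\cdot\alpha_-^b\cdot V=0$ whenever $a+b=\dim V$ and $a\neq b$. So $\dim V=2m$ is even. Computing the dynamical degrees on $\widetilde V$ with the class $\alpha_++\alpha_-$ gives $d_j=\lambda^{\min(j,2m-j)}$. Thus (H2) holds as well, and Theorem \ref{thm:main} applies to $\widetilde V$.
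\end{proof}

\end{document}
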